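\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{mathrsfs}

\newtheorem{prop}{\bfseries Proposition}
\newtheorem{theo}[prop]{\bfseries Theorem}
\newtheorem{lemm}[prop]{\bfseries Lemma}
\newtheorem{coro}[prop]{\bfseries Corollary}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\numberwithin{prop}{section}

\def\ZZ{{\bf Z}}
\def\FF{{\bf F}}
\def\P{{{\bf P}^1_k}}
\def\MM{{\mathscr M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{On solvable covers of bounded genus and the uniformization by radicals of curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$, and call a curve $X/k$ {\it solvable} if it has a separable map to the projective line with solvable monodromy group. We want to decide whether every curve over $\overline\FF_p$ is solvable. Over the complex numbers, Zariski proved that the generic curve of genus $g\geq7$ is not (cf.~\cite{Zariski}). By the work of Guralnick, Thompson and Neubauer, the indecomposable solvable covers of given genus $g\geq2$ have bounded degree, so that complex solvable curves of genus $g\geq7$ are not even Zariski dense in moduli (cf.~\cite{GT}, \cite{Neubauer}). These arguments count branch points and need tame ramification. In characteristic $p$, every curve covers the line with a single branch point (cf.~\cite{Katz}, and~\cite{Guralnick} for a survey of monodromy questions in this setting). Moreover, a statement about the generic curve says nothing over $\overline\FF_p$, where countably many proper subvarieties can contain all the points of the moduli space. One needs a bound on the degree, and there is none in general. Our main result, Theorem~\ref{main}, describes the exceptions: an indecomposable solvable cover of the line of genus $g\geq2$ either has degree bounded in terms of $g$ alone, or is the function $t$ on a curve
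$$t^m=x(x-1)^{q-1}$$
where $q$ is a power of $p$ and $m\leq4g$. We deduce that, in every characteristic, solvable curves of genus $g\geq7$ are not Zariski dense, and that non-solvable curves of genus $g$ exist over all sufficiently large finite fields. To our knowledge, these questions had not been settled in the presence of wild ramification.

Section 1 collects the conventions and the classical facts that we use. In section 2 we split the genus of a solvable cover into contributions of cyclic covers and derive the basic inequalities. Section 3 contains three auxiliary results on Galois covers and linear groups, which lead in section 4 to the classification in large degree. In section 5 we count moduli and reach the curves over finite fields. We end with examples of the exceptional covers.

\section{Some notation}

Curves are smooth, proper and connected over $k$, and a {\it cover} is a finite separable morphism of curves. We write $g_X$ or $g(X)$ for the genus of $X$, $J(X)$ for its Jacobian and $\sigma(X)$ for its $p$-rank. A cover is {\it solvable} if the group of its Galois closure is solvable, that is, if it can be expressed by radicals and roots of Artin--Schreier equations. It is {\it indecomposable} if it has degree $>1$ and is not a composite of two covers of smaller degree.

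Let $Y\to C$ be a Galois cover with group $\Gamma$. For $P\in C$ and $s>-1$, let $\Gamma_P^s$ be the upper ramification group at a chosen point above $P$; for $s\leq0$ it is the inertia group. If $\Omega$ is a finite $\Gamma$-set, put
$$e(\Omega)=\frac1{|\Omega|}\sum_{\omega\in\Gamma\backslash\Omega}\bigl(2g(Y/\Gamma_\omega)-2\bigr)$$
The Riemann--Hurwitz and conductor-discriminant formulas (cf.~\cite[Ch.~IV, VI]{Serre}) give
\begin{equation}\label{RH}
e(\Omega)=2g_C-2+\sum_{P\in C}\int_{-1}^\infty\Bigl(1-\frac{|\Gamma_P^s\backslash\Omega|}{|\Omega|}\Bigr)ds
\end{equation}
For $\Omega=\Gamma$ we obtain the number $\kappa(Y/C)=(2g_Y-2)/|\Gamma|$. It satisfies $\kappa(Y/C)\geq\kappa(Y'/C)$ for every Galois subcover $Y'$. If $i(\gamma)$ is the number of fixed points of $\gamma\neq1$ on $Y$, counted with multiplicity, then for every subgroup $\Delta\subset\Gamma$ we have
\begin{equation}\label{fixed}
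2g_Y-2=|\Delta|\bigl(2g(Y/\Delta)-2\bigr)+\sum_{\gamma\in\Delta\setminus1}i(\gamma)
\end{equation}
We need the following facts on a finite group of automorphisms of a curve.
\begin{itemize}
\item In genus at least $2$, its order is bounded in terms of the genus, independently of $p$ (cf.~\cite{Stichtenoth}).
\item In genus $1$, its translations form a normal subgroup of index at most $24$, and the stabilizers of points have order at most $24$.
\item In genus $0$, it belongs to Dickson's list (cf.~\cite[II.8.27]{Huppert}). If it is solvable of order $>24$ then, for a suitable coordinate $z$ and an integer $d$ prime to $p$, it is the group $\mu_d$ of the maps $z\mapsto\zeta z$, the dihedral group generated by $\mu_d$ and $z\mapsto1/z$, or a group $T\rtimes\mu_d$ with $T\neq1$ a group of translations. If it is a direct product of three non-trivial groups then it is some $\mu_d$ or some $T$.
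\end{itemize}

Let now $f:X\to C$ be an indecomposable solvable cover of degree $n$, with Galois closure $Y$ and group $G$. By a theorem of Galois, $n=\ell^a$ is a power of a prime $\ell$ and $G=V\rtimes H$ acts by affine maps on $V=\FF_\ell^a$, the group $H\subset\GL(V)$ being irreducible. We keep throughout the notation
$$X=Y/H,\qquad Z=Y/V,\qquad U=\Hom(V,\FF_\ell)$$
A non-trivial normal subgroup of $H$ fixes no non-zero vector of $U$; in particular it is not an $\ell$-group. Let $\varphi(\gamma)$ be the proportion of the points of $V$ fixed by $\gamma\in G$. It is zero for a non-trivial translation, and is at most $|U^h|/n$ if $\gamma$ has linear part $h$. Hence $\varphi(\gamma)\leq1/2$ for $\gamma\neq1$.

A {\it block} is a subspace of $U$ whose distinct translates under $H$ form a direct sum decomposition $U=\bigoplus_{w\in I}U_w$. The stabilizer $H_w$ of $U_w$ acts irreducibly on it, through a quotient $\overline H_w$. Given such a decomposition, we denote by $K$ the kernel of the action of $H$ on $I$. For $S\subset I$ we put $U_S=\bigoplus_{w\in S}U_w$, and we let $Z_S$ be the quotient of $Z$ by the subgroup of $K$ acting trivially on $U_S$. The curves $Z_{\{w\}}$ are Galois over $Z/K$, the compositum of those with $w\in S$ is $Z_S$, and $Z_I=Z$.

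\section{Solvable covers. First estimates}

For $\lambda\in U\setminus0$ with stabilizer $H_\lambda$, the homomorphism $(v,h)\mapsto\lambda(v)$ on $V\rtimes H_\lambda$ defines a cyclic cover of degree $\ell$
$$W_\lambda\longrightarrow Z_\lambda=Z/H_\lambda$$
Let $b_\lambda$ be the degree of its conductor, so that its different has degree $(\ell-1)b_\lambda$, and set $t_\lambda=2g(Z_\lambda)-2+b_\lambda$.

\begin{lemm}\label{pieces} The integers $t_\lambda$ are non-negative and
$$2g_X-2g_C=\sum_{\lambda\in H\backslash(U\setminus0)}t_\lambda$$
In particular $g(Z_\lambda)\leq g_X+1$ and $b_\lambda\leq2g_X+2$ for every $\lambda\neq0$.
\end{lemm}

\begin{proof} Identify $\FF_\ell$ with the $\ell$-th roots of unity, so that $\lambda$ becomes a character of $V\rtimes H_\lambda$, and let $\chi_\lambda=\Ind_{V\rtimes H_\lambda}^G\lambda$. The permutation representation of $G$ on $V$ contains each character $\lambda$ of $V$ once, and $H_\lambda$ acts trivially on the corresponding line. Its character is therefore $1+\sum\chi_\lambda$, the sum running over the orbits. Take multiplicities in the first \'etale cohomology group of $Y$. By Frobenius reciprocity, the multiplicity of $\chi_\lambda$ is that of $\lambda$ in $H^1(W_\lambda)$. The character of this last space is rational, so the multiplicity is $(2g(W_\lambda)-2g(Z_\lambda))/(\ell-1)=t_\lambda$.
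\end{proof}

\begin{lemm}\label{base} If $g_C\geq1$ then either $n\leq8(g_X-g_C)$ or $f$ is an \'etale cover of a curve of genus one.
\end{lemm}

\begin{proof} We have $2g_X-2g_C=(n-1)(2g_C-2)+r$, where $r$ is the degree of the different. A non-trivial element of $G$ has at most $3n/4$ cycles on $V$, so that $r\geq n/4$ if $f$ is ramified.
\end{proof}

Until the end of section 4, we fix an integer $g\geq2$, and $f$ denotes an indecomposable solvable cover $X\to\P$ with $g_X\leq g$. A number is {\it large} if it exceeds a suitable bound depending only on $g$. The next lemma allows us to argue by induction on blocks.

\begin{lemm}\label{block} Let $U_w$ be a block with more than $8g$ elements. There is an indecomposable solvable cover $f_w:X_w\to\P$ with $g(X_w)\leq g$ for which the roles of $U$ and $H$ are played by $U_w$ and $\overline H_w$.
\end{lemm}

\begin{proof} We may assume that $U_w\neq U$. The dual of $U_w$ is a quotient of $V$ on which $V\rtimes H_w$ acts primitively. This action defines an indecomposable solvable cover $X_w\to C_w=Z/H_w$. For $\lambda\in U_w\setminus0$ we have $H_\lambda\subset H_w$, so that the cover $W_\lambda\to Z_\lambda$ is the same for $X_w$ as for $X$. Distinct $H_w$-orbits in $U_w$ lie in distinct $H$-orbits, and Lemma~\ref{pieces} gives $g(X_w)-g(C_w)\leq g$. If $g(C_w)\geq1$ then Lemma~\ref{base} shows that $X_w\to C_w$ is an isogeny of elliptic curves, so that $\overline H_w=1$. The module $U$ is then induced from a trivial one and has a non-zero invariant vector, which contradicts its irreducibility.
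\end{proof}

\begin{lemm}\label{upper} Let $\Gamma$ be a subgroup of $G$ of index $j$. Suppose that $\varphi\leq\varphi_1$ on $\Gamma\setminus1$ and $\varphi\leq\varphi_2$ on $G\setminus\Gamma$, with $0\leq\varphi_1,\varphi_2\leq1/4$. Then, for $C'=Y/\Gamma$,
$$\kappa(Y/C')\leq\frac{4gj}n+4\varphi_1+4j\varphi_2$$
\end{lemm}

\begin{proof} Put $\kappa=\kappa(Y/\P)$, so that $\kappa(Y/C')=j\kappa$. We may assume that $\kappa\geq0$. Averaging~\eqref{fixed} over the stabilizers of the points of $V$, we find
$$\kappa=\frac{2g_X-2}n+\frac1{|G|}\sum_{\gamma\neq1}i(\gamma)\varphi(\gamma)$$
By~\eqref{fixed} again, the sum of the numbers $i(\gamma)/|G|$ is $\kappa+2$ over $G\setminus1$, and is at most $\kappa+2/j$ over $\Gamma\setminus1$. Hence $\kappa\leq2g/n+\varphi_1(\kappa+2/j)+\varphi_2(\kappa+2)$. Since $\varphi_1+\varphi_2\leq1/2$, the lemma follows.
\end{proof}

\section{A Galois interlude. Composita and linear groups}

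For wild covers, $\kappa$ can be positive and arbitrarily small. Hurwitz's lower bound nevertheless survives for abelian groups.

\begin{lemm}\label{gap} Let $E\to D$ be a Galois cover whose group has an abelian subgroup $A$ of index at most $j$. If $g_E\geq2$ then $\kappa(E/D)\geq1/(42j)$.
\end{lemm}

\begin{proof} By the Hasse--Arf theorem, the upper breaks of $E\to E/A$ are integers. By~\eqref{RH}, the number $(2g_E-2)/|A|$ is then of the form $2h-2+\sum(1-1/e_i)$ with integers $h\geq0$ and $e_i\geq2$. A positive number of this form is at least $1/42$.
\end{proof}

\begin{lemm}\label{compositum} Consider finitely many Galois covers $E_i\to D$. If every compositum of at most four of them has genus at most one, then so does the compositum of all of them.
\end{lemm}

\begin{proof} Suppose that a compositum $E'$ of at most three of the covers has genus one. Each $E'E_i$ is then \'etale over $E'$, hence so is the full compositum, which has genus one.

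Otherwise, all the composita of at most three covers are rational, and we claim that the full one is rational too. If not, let $E=E_1\cdots E_r$ be a compositum of positive genus with $r$ minimal, so that $r\geq4$. Let $N_i$ be the Galois group of $E$ over the compositum of the $E_j$ with $j\neq i$. The groups $N_i$ are non-trivial and their product $N$ is direct. The group $N/N_1$ acts faithfully on the rational curve $E/N_1$ and is a direct product of at least three non-trivial groups. It is therefore some $\mu_d$ or a group of translations. In the first case $E/N_1\to E/N$ is tame with two branch points. In the second it has one branch point, with unique break $1$. In both cases the branch points are totally ramified. The same holds for $E/N_2\to E/N$. These two covers share the non-trivial subcover $E/N_1N_2$, so they have the same type and the same branch points. Their compositum $E\to E/N$ is thus tame with two branch points, or has one branch point and trivial ramification groups for $s>1$. Formula~\eqref{RH} gives $2g_E-2<0$ in both cases, a contradiction.
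\end{proof}

The third assertion below belongs to the classical theory of primitive solvable linear groups (cf.~\cite{MW}). We include a proof of the rough form that we need.

\begin{lemm}\label{linear} Let $h\in H\setminus1$.
\begin{enumerate}
\item We have $\varphi(h)\leq n^{-1/\log_2|H|}$.
\item If $H$ has an abelian normal subgroup of index at most $24$ then $\varphi(h)\leq n^{-1/48}$.
\item If $U$ has no proper block then $\varphi(h)\leq n^{-1/4}$, and $H$ has an abelian normal subgroup of index at most $a^{3+4\log_2a}$.
\end{enumerate}
\end{lemm}

\begin{proof} Let $c(h)$ be the codimension of $U^h$, so that $\varphi(h)=n^{-c(h)/a}$ and $c([h,x])\leq2c(h)$ for any $x\in H$. If the normal closure of $h$ is generated by $r$ conjugates then $rc(h)\geq a$, since it fixes no non-zero vector. One can always take $r\leq\log_2|H|$, which gives the first assertion. For the second, let $A$ be the given subgroup. An element centralizing $A$ has at most $24$ conjugates, and any other element has a non-trivial commutator lying in $A$.

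Suppose that $U$ has no proper block and let $A$ be a maximal abelian normal subgroup. By Clifford's theorem $U$ is homogeneous under $A$, so that $A$ spans a field $F$ of endomorphisms. Thus $A$ is cyclic, $c=a$ on $A\setminus1$, and the centralizer $D$ of $A$ has index at most $a$. Let $B$ be maximal among the normal subgroups of $H$ with $A\subset B\subset D$ and $B/A$ abelian. Its center is $A$. Its centralizer is also $A$: otherwise it would contain a normal subgroup $E\supsetneq A$ of $H$ with $E/A$ abelian, and the maximality of $B$ would put $E$ in the center of $B$. Hence any $h\notin A$ has a non-trivial commutator in $B$, and any element of $B\setminus A$ has a non-trivial commutator in $A$. This gives $c(h)\geq a/4$.

Representatives of $B/A$ are eigenvectors, with distinct characters, for the conjugation action of $B$ on ${\rm End}_F(U)$. Thus $|B/A|\leq a^2$, and commutators identify $B/A$ with $\Hom(B/A,A)$. An element of $D$ acting trivially on $B/A$ therefore induces an inner automorphism of $B$, and so lies in $B$. We obtain $|D/B|\leq|{\rm Aut}(B/A)|\leq a^{4\log_2a}$, whence the bound on the index of $A$.
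\end{proof}

\section{Solvable covers. Large degree}

The main step is to prove that $g_Z\leq1$ when $n$ is large. We first treat the case without proper blocks, and then show that the conclusion passes from a large block to the next one.

\begin{prop}\label{primitive} If $U$ has no proper block and $n$ is large then $g_Z\leq1$.
\end{prop}

\begin{proof} Suppose that $g_Z\geq2$. Lemmas~\ref{gap} and~\ref{linear}, together with Lemma~\ref{upper} for $\Gamma=G$, give
$$\frac1{42\,a^{3+4\log_2a}}\leq\kappa(Z/\P)\leq\kappa(Y/\P)\leq\frac{4g}n+4n^{-1/4}$$
Since $a\leq\log_2n$, this bounds $n$.
\end{proof}

\begin{prop}\label{index} Suppose that $g_Z\leq1$ and that $n$ is large. If $Z$ is rational and $H=T\rtimes\mu_d$ with $T\neq1$ then $d\leq24$. In all cases, $H$ has an abelian normal subgroup of index at most $24$.
\end{prop}

\begin{proof} The second assertion follows from the first and from the facts recalled in section 1. Suppose that $H=T\rtimes\mu_d$ with $T\neq1$ and $d>24$. We have $\ell\neq p$, because $T$ is a normal $p$-subgroup. The group $\mu_d$ permutes freely the non-trivial characters of $T$, so that $d<|T|$ and $d\leq a$. The tame cover $Y\to Z$ is branched at some point other than $\infty$, hence along a $T$-orbit $\Sigma_0$ of $|T|>24$ points. In particular $g_Y\geq2$.

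Decompose $U$ into its homogeneous components $U_i$ under $T$. On each of them, $T$ acts through a group of order $p$ without non-zero fixed vectors, so that $|U_i|\geq3$. Choose $\lambda=\sum\lambda_i$ at random, the $\lambda_i$ being independent and uniform in $U_i\setminus0$. Then $H_\lambda\cap T=1$, so that $|H_\lambda|\leq d$. Let $v\in V\setminus0$, and choose $i$ such that $U_i$ does not annihilate $v$. The variable $\lambda_i(v)$ takes each value with probability at most $|U_i|/(\ell(|U_i|-1))\leq2/3$. Hence $\lambda(v)\neq0$ with probability at least $1/3$. Applying this to generators of the inertia groups along $\Sigma_0$, we find a $\lambda$ which is ramified at $|T|/3$ or more points of $Z$. It follows that
$$\frac{|T|}{3d}\leq b_\lambda\leq2g+2$$
and so $|H|\leq(6g+6)(\log_2n)^2$. Lemma~\ref{gap} for the subgroup $V$ and Lemmas~\ref{upper} and~\ref{linear} now give
$$\frac1{42|H|}\leq\kappa(Y/\P)\leq\frac{4g}n+4n^{-1/\log_2|H|}$$
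which is impossible for large $n$.
\end{proof}

\begin{prop}\label{step} Let $U=\bigoplus_{w\in I}U_w$ be a decomposition into $d\geq2$ blocks which are permuted primitively by $H$. If $|U_w|$ is large and $\overline H_w$ has an abelian normal subgroup of index at most $24$, then $g_Z\leq1$.
\end{prop}

\begin{proof} Set $n_0=|U_w|$ and $C'=Z/K$. The group $H/K$ is primitive and solvable, hence affine. Its order is at most $d^{1+\log_2d}\leq4^d$, and its non-trivial elements have at most $3d/4$ cycles on $I$. We can therefore apply Lemma~\ref{upper} to $\Gamma=V\rtimes K$ with $\varphi_2=n_0^{-d/4}$ and, by Lemma~\ref{linear} for $\overline H_w$, with $\varphi_1=n_0^{-1/48}$. We obtain
$$\kappa(Y/C')\leq4g(4/n_0)^d+4n_0^{-1/48}+4(4n_0^{-1/4})^d$$
For large $n_0$ this is less than $1/(42\cdot24^4)$, whatever the value of $d$. If $|S|\leq4$, the group of $Z_S\to C'$ has an abelian subgroup of index at most $24^4$, so that $g(Z_S)\leq1$ by Lemma~\ref{gap}. We conclude by Lemma~\ref{compositum}.
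\end{proof}

There remains the case of many small blocks. Here $\varphi$ need not be small and Lemma~\ref{upper} is of no use. We compensate by using many blocks with the same ramification.

\begin{prop}\label{many} For every integer $B$ there are integers $L$ and $M$, depending only on $g$ and $B$, with the following property. Let $U=\bigoplus_{w\in I}U_w$ be a decomposition into at least $M$ blocks of cardinality at most $B$. For each $w$, let $\Omega_w$ be an $H_w$-orbit in $U_w\setminus0$, and put $\Omega_S=\prod_{w\in S}\Omega_w\subset U_S$. Suppose that
\begin{equation}\label{star}
g(Z/K_\lambda)\leq g+1\qquad\text{whenever }|S|\leq L\text{ and }\lambda\in\Omega_S
\end{equation}
Then $g_Z\leq1$.
\end{prop}

\begin{proof} Put $C'=Z/K$ and $R=B(2g+2)$. We apply~\eqref{RH} to the $K$-sets $\Omega_S$. For a subgroup $N\subset K$, the ratio $|N\backslash\Omega_S|/|\Omega_S|$ is the mean of $1/|N\lambda|$ over $\lambda\in\Omega_S$. Each $\Omega_w$ spans $U_w$, so this ratio is at most $1-1/B$ as soon as $N$ acts non-trivially on $U_S$. For $|S|\leq L$ we have $e(\Omega_S)\leq2g$ by~\eqref{star}, and therefore
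\begin{equation}\label{measure}
\sum_{P\in C'}{\rm length}\,\{s>-1\,\,|\,\,K_P^s\text{ acts non-trivially on }U_S\}\leq R
\end{equation}
We take $L>R$. Then $Z\to C'$ has at most $R$ branch points: given $R+1$ of them, we could choose for each a block on which its inertia acts non-trivially, against~\eqref{measure}. The subgroup $H'\subset H$ fixing all these points of $C'$ is normal of index at most $R!$, so its orbits on $I$ have at least $M/R!$ elements.

Suppose that $g_Z\geq2$. By Lemma~\ref{compositum} there is a non-empty set $S_0$ of at most four blocks with $g(Z_{S_0})\geq2$. The degree of $Z_{S_0}\to C'$ is at most $D=(B!)^4$, so that $\kappa(Z_{S_0}/C')\geq2/D$. Let $\delta(P,s)\leq D$ be the order of the image of $K_P^s$ in $\Gal(Z_{S_0}/C')$. Since $H'$ fixes the branch points, this order does not change if we replace $S_0$ by a translate under $H'$.

Choose $r$, depending only on $g$ and $B$, such that the probability $\varepsilon$ of fewer than $D$ successes in $r$ independent trials of probability $1/B$ satisfies $R\varepsilon<2/D$. If $M>16r\,R!$, there are $r$ pairwise disjoint $H'$-translates $S_1,\dots,S_r$ of $S_0$, because a random translate meets a given set of at most $4r$ blocks with probability less than one. Let $S$ be their union. Fix $N=K_P^s$, choose $\lambda$ uniformly in $\Omega_S$, and reveal its components on $S_1,\dots,S_r$ in turn. As long as the stabilizer in $N$ of the revealed components has index less than $\delta(P,s)$, it acts non-trivially on the next $U_{S_i}$, and its index increases with probability at least $1/B$. Hence $|N\lambda|\geq\delta(P,s)$ with probability at least $1-\varepsilon$, and
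$$\frac{|N\backslash\Omega_S|}{|\Omega_S|}\leq\frac1{\delta(P,s)}+\varepsilon$$
We use this where $\delta(P,s)>1$. By~\eqref{RH}, and by~\eqref{measure} for $S_0$, we get
$$e(\Omega_S)\geq\kappa(Z_{S_0}/C')-R\varepsilon>0$$
So there is a $\lambda\in\Omega_S$ such that $E=Z/K_\lambda$ has genus at least two.

If $K_\lambda$ acts non-trivially on a block $U_w$ with $w\notin S$, add $w$ to $S$ and give $\lambda$ a component in $\Omega_w$ which is not fixed by $K_\lambda$. This at least doubles the degree of $Z/K_\lambda\to E$. A cover of $E$ of genus at most $g+1$ has degree at most $g$. If $L\geq4r+g$, condition~\eqref{star} thus forces the process to stop in fewer than $g$ steps. At the end, $K_\lambda$ acts trivially on the blocks outside $S$, and so $|K|\leq B^L(B!)^L$. A non-trivial element of $K_\lambda$ would have at most $|K|$ conjugates in $H$, each acting non-trivially on at most $L$ blocks. By transitivity every block would occur, which is impossible if $M>LB^L(B!)^L$. Hence $K_\lambda=1$ and $2\leq g_Z\leq g+1$. But $Z$ has $|H|\geq M$ automorphisms, which is absurd if $M$ is large enough.
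\end{proof}

To verify~\eqref{star} we use a theorem of Seress (cf.~\cite{Seress}): the points of a set on which a finite solvable group acts faithfully can be coloured with five colours in such a way that only the identity preserves the colouring.

\begin{theo}\label{linearpart} If $n$ is large then $g_Z\leq1$.
\end{theo}

\begin{proof} Let $U_1$ be a minimal block. A maximal chain of subgroups from its stabilizer to $H$ gives blocks $U_1\subset U_2\subset\dots\subset U_r=U$ such that each $U_{j+1}$ is a direct sum of translates of $U_j$, permuted primitively by its stabilizer. Choose $N>8g$ such that Propositions~\ref{primitive}, \ref{index} and~\ref{step} hold with ``large'' meaning ``at least $N$''. Call $U_j$ {\it good} if $|U_j|\geq N$ and the conclusion of the theorem holds for the cover attached to $U_j$ by Lemma~\ref{block}. By Propositions~\ref{index} and~\ref{step}, if $U_j$ is good then so is $U_{j+1}$. It is thus enough to find one good block in the chain.

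If $|U_1|\geq N$ then $U_1$ is good by Proposition~\ref{primitive}. Suppose that $|U_1|<N$ and $n>N^4$. Let $j$ be the first index such that $U_j$ is the sum of at least five translates of $U_1$. Then $U_j$ is the sum of $d$ translates of $U_{j-1}$, and $|U_{j-1}|\leq N^4$. Let $L$ and $M$ be given by Proposition~\ref{many} for $B=N^4$, and choose $d_0\geq\max\{M,N\}$ such that
$$2^{x-L}>x^{1+\log_2x}\,2^{3x/4}\qquad\text{for }x\geq d_0$$

Suppose first that $d\geq d_0$, and work with the cover attached to $U_j$ and its $d$ blocks. They are permuted by an affine group, so at most $d^{1+\log_2d}2^{3d/4}$ sets of blocks have a non-trivial stabilizer. Every set $S$ of at most $L$ blocks is therefore contained in a set $S'$ with trivial stabilizer. Choose the orbits $\Omega_w$ arbitrarily, and extend a given $\lambda\in\Omega_S$ to $\lambda'\in\Omega_{S'}$. The stabilizer of $\lambda'$ lies in $K_\lambda$, so that $Z_{\lambda'}$ covers $Z/K_\lambda$ and~\eqref{star} follows from Lemma~\ref{pieces}. Hence $U_j$ is good.

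Suppose now that $d<d_0$, and decompose $U$ into the translates $U_w$ of $U_j$. They have at most $B=N^{4d_0}$ elements. Define the weight of a vector as the number of its non-zero components on the translates of $U_1$; it is invariant under $H$. Take a colouring $c:I\to\{1,\dots,5\}$ preserved only by the identity of $H/K$, and let $\Omega_w$ be an orbit of vectors of weight $c(w)$. The stabilizer of any element of $\Omega_I$ lies in $K$. As above, this gives~\eqref{star}, now for all $S$. For large $n$ there are enough blocks to apply Proposition~\ref{many}.
\end{proof}

We can now describe the covers of large degree.

\begin{theo}\label{main} For every $g\geq2$ there is an integer $N(g)$, independent of $k$ and $p$, with the following property. Let $f:X\to\P$ be an indecomposable solvable cover with $g_X=g$, of degree $q>N(g)$. Then $q$ is a power of $p$ and, up to isomorphisms of the source and the target, $f$ is the function $t$ on the smooth model of the curve
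$$t^m=x(x-1)^{q-1}$$
where $m$ is prime to $p$ and $m-\gcd(m,q-1)=2g$. In particular $2g<m\leq4g$, and $X$ is one of finitely many curves, each of which has a non-trivial automorphism.
\end{theo}

\begin{proof} Here $n=q$. By Theorem~\ref{linearpart} we have $g_Z\leq1$. Proposition~\ref{index} and Lemmas~\ref{upper}, \ref{gap} and~\ref{linear} then show that $\kappa=\kappa(Y/\P)$ satisfies
$$\frac1{42|H|}\leq\kappa\leq\frac{4g}n+4n^{-1/48}$$
Thus $\kappa$ is as small as we wish, and $|H|$ is large. The branch locus $\Sigma$ of $Y\to Z$ is not empty, since $g_Y\geq2$, and the Riemann--Hurwitz formula gives $|\Sigma|\leq4+2\kappa|H|$. The points of $\Sigma$ therefore have stabilizers of order greater than $24$ in $H$, and so $Z$ is rational. If $H=T\rtimes\mu_d$ with $T\neq1$, then $Y\to Z$ is tame and $\Sigma$ contains a point other than $\infty$, whose stabilizer has order at most $d\leq24$. This is excluded. Hence $H$ is $\mu_d$ or the corresponding dihedral group, with $d$ large, and $\Sigma\subset\{0,\infty\}$. As $Y$ is not rational, the ramification is wild and $\ell=p$.

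By Artin--Schreier theory, $U$ is an $H$-stable $\FF_p$-subspace of
$$k[z,z^{-1}]/\{y^p-y\}\cong\bigoplus_{p\nmid j}kz^j$$
The subgroups of $\mu_d$ are normal in $H$, so that $H_\lambda\cap\mu_d=1$ for $\lambda\neq0$. In particular $Z\to Z_\lambda$ is \'etale at $0$ and $\infty$. We have $t_\lambda=b_\lambda-2$, and $t_\lambda\geq|j|-1$ if $z^j$ occurs in $\lambda$.

Suppose that $H$ is dihedral. The simple $\mu_d$-submodules of $U$ have $Q=|\FF_p(\mu_d)|$ elements. Either $n\geq Q^2$, or $n=Q$ and $\zeta\mapsto\zeta^{-1}$ extends to an automorphism of $\FF_Q$. In both cases $d\leq\sqrt n+1$. If some $z^j$ with $|j|\geq2$ occurs in $U$, it occurs in at least half of its elements. There are then at least $n/(4d)$ orbits with $t_\lambda>0$, which contradicts Lemma~\ref{pieces}. So the elements of $U$ have the form $\lambda=\alpha z+\beta z^{-1}$. If $\alpha\beta=0$ then $t_\lambda=0$.

We also have $t_\lambda=0$ if $\beta/\alpha\in\mu_d$, that is, if $\lambda$ is fixed by a reflection $h$. To see this, we must check that $W_\lambda\to Z_\lambda$ is unramified below the fixed points of $h$. There the inertia group is generated by an element $(v,h)$ of order two, so the claim is clear for odd $p$. For $p=2$, the module $V$ is free over $\FF_2[h]$, since over $\overline\FF_2$ the element $h$ exchanges the eigenspaces of $\mu_d$ in pairs. Thus $v\in(1+h)V$ and $\lambda(v)=0$.

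As $g>0$, there is therefore a $\lambda$ with $\alpha\beta\neq0$ and $\beta/\alpha\notin\mu_d$, and any such element has $t_\lambda=2$. Now $U$ is stable under multiplication by the scalars $\zeta+\zeta^{-1}$, hence by the field they generate, which has at least $d/2$ elements. The product $\alpha\beta$ is invariant under $H$. The multiples of $\lambda$ thus give at least $(d-2)/4$ orbits with $t_\lambda=2$, again against Lemma~\ref{pieces}.

We conclude that $H=\mu_d$. Then $\FF_p(\mu_d)=\FF_q$, and $H$ has $r=(q-1)/d$ orbits on $U\setminus0$, all free. Each projection $U\to kz^j$ is zero or injective, so the same exponents occur in all $\lambda\neq0$ and $2g=rt_\lambda$. Hence $r\leq2g$, and these exponents satisfy $|j|\leq2g+1$. If $j$ and $j'$ both occur then $\zeta^j$ and $\zeta^{j'}$ are conjugate over $\FF_p$ for a generator $\zeta$ of $\mu_d$. Exchanging them if necessary, we get $j'\equiv p^ij\pmod d$ with $0\leq i\leq a/2$. For large $q$ we have
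$$|j'-p^ij|\leq(2g+1)(1+\sqrt q)<\frac{q-1}{2g}\leq d$$
so that $j'=p^ij$, and then $j'=j$ since $p\nmid j'$. Thus a single exponent $j$ occurs, and it is prime to $d$ because $H$ acts faithfully.

After inverting and rescaling $z$ if necessary, we have $U=\FF_qz^j$ with $j>0$, and $Y$ is the curve $y^q-y=z^j$. The complements of $V$ in $G$ are conjugate, so we may assume that $H$ acts by $(y,z)\mapsto(\zeta^jy,\zeta z)$. The invariant functions $t=z^d$ and $x=y^{q-1}$ satisfy $t^m=x(x-1)^{q-1}$ with $m=rj$. This equation is irreducible of degree $q$ in $x$, so it defines $X$. Finally $\gcd(m,q-1)=r$ and $2g=r(j-1)=m-r$. The curve depends only on $m$ and on $q$ modulo $m$, and $\mu_m$ acts faithfully on it.
\end{proof}

\section{Solvable curves. Finite fields}

To pass from Theorem~\ref{main} to curves over finite fields, we must check that the covers of bounded degree do not fill the moduli space $\MM_g$. Let $\tau(X)$ be the least transcendence degree over $\FF_p$ of an algebraically closed field of definition of $X$. In genus $g\geq2$, it is the dimension of the closure of the point of $X$ in $\MM_g\otimes\FF_p$. We recall three results.
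\begin{itemize}
\item A curve of genus $g\geq2$ and $p$-rank $g-c$ has $\tau\leq3g-3-c$ (cf.~\cite{FvdG}). If it is hyperelliptic and $p>2$, it has $\tau\leq2g-1-c$ (cf.~\cite{GP}).
\item Abelian varieties over a separably closed field acquire no new homomorphisms and no new abelian subvarieties over larger fields (cf.~\cite{Conrad}).
\item For $p>2$, the Rapoport--Zink space of principally polarized $p$-divisible groups quasi-isogenous to a given one, of dimension $g$ and $p$-rank $g-c$ with $c\leq3$, has dimension at most $\lfloor c^2/4\rfloor$ (cf.~the dimension formula of~\cite{Viehmann}).
\end{itemize}
The next lemma is proved by an infinitesimal argument which is familiar over the complex numbers.

\begin{lemm}\label{simple} If $X$ has genus $g\geq2$ and $J(X)$ is not simple then $\tau(X)\leq2g-2$.
\end{lemm}

\begin{proof} Using a fine moduli space with level structure, we obtain $X$ from the generic fibre of a family over a smooth base of dimension $\tau(X)$ with injective Kodaira--Spencer map. After an \'etale base change, the Jacobian $J$ has a proper non-zero abelian subvariety $A$. Let $A'$ be its complement for the polarization. The images in $H^1_{dR}(X)$ of the de Rham cohomology of $J/A$ and of $J/A'$ are orthogonal, and stable under the Gauss--Manin connection $\nabla$. The two quotient maps are smooth, so the invariant forms pull back to non-zero subspaces $E,E'\subset H^0(\Omega^1_X)$ whose dimensions add up to $g$. For $\omega\in E$, $\omega'\in E'$ and a tangent vector $\xi$ to the base, we get
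$$\langle\xi,\omega\omega'\rangle=\pm\langle\nabla_\xi\omega,\omega'\rangle=0$$
By Hopf's lemma on bilinear maps without zero divisors, the products $\omega\omega'$ span a space of quadratic differentials of dimension at least $g-1$. Hence $\tau(X)\leq3g-3-(g-1)$.
\end{proof}

\begin{lemm}\label{cyclic} Let $D$ be a curve defined over an algebraically closed subfield $k_1\subset k$, and let $W\to D$ be a $\ZZ/\ell$-cover over $k$ with conductor of degree $b$. It is defined over an extension of $k_1$ of transcendence degree at most $b$. If $\ell$ is odd and an involution $\iota$ of $D$, defined over $k_1$, sends the class of the cover to its opposite, then we can replace $b$ by $b/2$.
\end{lemm}

\begin{proof} For $\ell\neq p$, the cover is defined over any algebraically closed field of definition of $D$ and its $b$ branch points. The fixed points of $\iota$ are defined over $k_1$ and the other branch points come in pairs, which gives both assertions.

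Suppose that $\ell=p$. At a branch point with parameter $u$ and conductor $j+1$, removing the $p$-th powers from the polar part gives the local class a unique representative $\sum c_iu^{-i}$ with $1\leq i\leq j$ and $p\nmid i$. Over an algebraically closed field, any finite set of such local classes comes from a global class unramified elsewhere, since $H^2(D,\ZZ/p)=0$. This class is unique up to the finite group $H^1(D,\ZZ/p)$, which does not grow with the field. So the cover is defined as soon as the points and the $c_i$ are, and each point costs at most $j+1$ parameters. In the presence of $\iota$, the data at a point determine those at its image. At a fixed point we can take $\iota^*u=-u$; only odd indices $i$ then occur, which leaves at most $(j+1)/2$ parameters.
\end{proof}

\begin{lemm}\label{isogeny} Let $X\to\P$ be an indecomposable solvable cover, where $X$ has genus $g\geq2$, $p$-rank $g-c$ and simple Jacobian. Choose $\lambda$ with $t_\lambda>0$, and let $\nu$ be the number of $H$-orbits which meet $\FF_\ell^*\lambda$.
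\begin{enumerate}
\item We have $\nu t_\lambda=2g$, and $J(W_\lambda)$ is isogenous to $J(Z_\lambda)\times J(X)^{(\ell-1)/\nu}$.
\item If $\ell\neq p$ or $c=0$ then $\tau(X)\leq\tau(W_\lambda)$.
\item If $\ell=p>2$ and $c\leq3$ then $\tau(X)\leq\tau(W_\lambda)+\lfloor c^2/4\rfloor$.
\end{enumerate}
\end{lemm}

\begin{proof} A rational representation $M$ of $G$ defines an abelian variety up to isogeny $\Hom_G(M,J(Y))$, additively in $M$, and permutation representations give the Jacobians of the quotients of $Y$. The non-trivial rational constituents of the permutation representation on $V$ correspond to the orbits of $\FF_\ell^*H$ on $U\setminus0$. Since $J(X)$ is simple, only the constituent $M$ attached to $\lambda$ contributes. Its character is the sum of the $\nu$ distinct characters $\chi_{i\lambda}$, with $i\in\FF_\ell^*$. The permutation characters of $W_\lambda$ and $Z_\lambda$ differ by $\sum_{i\neq0}\chi_{i\lambda}$, whence the first assertion.

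Let $k_1$ be an algebraically closed field of definition of $W_\lambda$. Then $J(X)$ is isogenous to an abelian variety $A$ defined over $k_1$. By Torelli's theorem, we only have to descend $J(X)$. If $c=0$ then $A$ is ordinary, and all its finite subgroup schemes are defined over $k_1$. In general, the part of the isogeny of degree prime to $p$ and the pull-back of the polarization to $A$ are defined over $k_1$. What remains is a point of a Rapoport--Zink space over $k_1$, which gives the third assertion.

Suppose finally that $\ell\neq p$. The affine hyperplanes of $V$ conjugate to $\ker\lambda$ form a transitive $G$-set. The corresponding curve $W'$ is the quotient of $W_\lambda$ by a group of automorphisms, so it is defined over $k_1$. Incidence between points and hyperplanes gives homomorphisms $J(X)\to J(W')\to J(X)$. On functions on $V$, their composite is the sum, over the conjugates $V'$ of $\ker\lambda$ under $H$, of all the translations by elements of $V'$. It acts on $M$ as $\ell^{a-1}$. So $J(X)$ is isogenous, by an isogeny of degree prime to $p$, to an abelian subvariety of $J(W')$, and is defined over $k_1$.
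\end{proof}

\begin{prop}\label{odd} Let $X$ be a curve of genus $g\geq5$ with $\tau(X)\geq3g-6$. If there is an indecomposable solvable cover $X\to C$ of odd degree then $\tau(X)\leq2g+1$.
\end{prop}

\begin{proof} By Lemma~\ref{simple} we may assume that $J(X)$ is simple, so that $C$ is rational. With the notation of Lemma~\ref{isogeny} we have $c\leq3$, and thus $\tau(X)\leq\tau(W_\lambda)+2$. Put $h=g(Z_\lambda)$ and $b=b_\lambda$. If $\nu\geq2$ then $2h-2+b\leq g$, and Lemma~\ref{cyclic} gives
$$\tau(W_\lambda)\leq\tau(Z_\lambda)+b\leq\max\{3g/2,\,g+2\}$$
which is enough.

Suppose that $\nu=1$, so that $g=h-1+b/2$. Some element of $H$ sends $\lambda$ to $-\lambda$, and it induces an involution $\iota$ of $Z_\lambda$ as in Lemma~\ref{cyclic}. If $h\leq1$, the pair $(Z_\lambda,\iota)$ has at most $h$ moduli and $\tau(W_\lambda)\leq g+1$. Assume that $h\geq2$ and let $h'$ be the genus of $Z_\lambda/\iota$. The curve $Z_\lambda$ is hyperelliptic or has a non-simple Jacobian, so that $\tau(Z_\lambda)\leq2h-1$ and $\tau(W_\lambda)\leq2g+1$. This settles the case $\ell\neq p$.

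For $\ell=p$ the involution is tame, and counting its branch points gives $\tau(Z_\lambda)\leq2h-1-h'$. Hence
$$\tau(W_\lambda)\leq2g+1-h'-b/2$$
and we are done unless $h'+b/2\leq1$. In that case $W_\lambda\to Z_\lambda$ has exactly $b/2$ branch points. The Deuring--Shafarevich formula (cf.~\cite{Subrao}) reads $\sigma(W_\lambda)-1=p(\sigma(Z_\lambda)-1)+(p-1)b/2$, and the genera satisfy the same relation. Comparing with the isogeny of Lemma~\ref{isogeny}, we find $h-\sigma(Z_\lambda)=c$. If $h'=0$ then $\tau(Z_\lambda)\leq2h-1-c$, and we conclude because $\lfloor c^2/4\rfloor\leq c$.

If $h'=1$ then $b=0$, and we may assume that $c>0$. The double covers of genus $h$ of elliptic curves form an irreducible family of dimension $2h-2=2g$. Its generic member is ordinary: when the branch points collide in pairs, it degenerates to two copies of an ordinary elliptic curve meeting transversally. Since $Z_\lambda$ is not ordinary, we get $\tau(W_\lambda)\leq2g-1$.
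\end{proof}

\begin{coro}\label{even} If $X$ has genus $g\geq7$ and there is an indecomposable solvable cover $X\to C$, then $\tau(X)<3g-3$.
\end{coro}

\begin{proof} Suppose that $\tau(X)=3g-3$. Then $J(X)$ is simple and ordinary, $C$ is rational, and $\ell=2$ by Proposition~\ref{odd}. Take $\lambda$ as in Lemma~\ref{isogeny} and put $h=g(Z_\lambda)$. We have $b_\lambda=2g+2-2h$ and $3g-3\leq\tau(Z_\lambda)+b_\lambda$, that is
$$\tau(Z_\lambda)\geq2h+g-5\geq2h+2$$
This forces $h\geq5$. Since $h\leq g+1$, we also have $\tau(Z_\lambda)\geq3h-6$. The group $H$ is not trivial, because $h>0$. A minimal normal subgroup $N$ of $H$ has odd order and does not fix $\lambda$. Choose a minimal subgroup $H'$ with $H_\lambda\subsetneq H'\subset H_\lambda N$. The cover $Z_\lambda\to Z/H'$ is indecomposable, solvable and of odd degree, which contradicts Proposition~\ref{odd}.
\end{proof}

\begin{theo}\label{finite} Let $g\geq7$.
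\begin{enumerate}
\item For every prime $p$, there is a dense open subset of $\MM_g\otimes\FF_p$ none of whose geometric points is a solvable curve.
\item For every prime power $q$ which is large in terms of $g$, there is a curve of genus $g$ over $\FF_q$ which is not solvable over $\overline\FF_q$.
\end{enumerate}
\end{theo}

\begin{proof} Let $\MM_g^0$ be the moduli scheme over $\ZZ$ of the curves without non-trivial automorphisms. It is a fine moduli scheme of finite type, whose fibres are non-empty and geometrically irreducible of dimension $3g-3$ (cf.~\cite{DM}, \cite{Poonen}). Let $X$ be a solvable curve in it. Factoring a solvable map to the line, we obtain an indecomposable solvable cover $X\to C$. Its degree is at most $\max\{8g,N(g)\}$, by Lemma~\ref{base} and Theorem~\ref{main}.

The covers of genus $g$ and of degree up to this bound all appear in one family, over a scheme of finite type over $\ZZ$. On any integral subscheme of the base, the Galois closure of the geometric generic fibre spreads out after a finite extension, so the monodromy action is constant on a dense open subset. The indecomposable solvable members therefore form a constructible set, and so does its image $S$ in $\MM_g^0$. By Corollary~\ref{even}, the fibre of $S$ at any prime $p$ has dimension at most $3g-4$. This gives the first assertion. The Lang--Weil estimates, which are uniform in a family of finite type (cf.~\cite{LW}), give
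$$|S(\FF_q)|=O(q^{3g-4}),\qquad|\MM_g^0(\FF_q)|=q^{3g-3}\bigl(1+O(q^{-1/2})\bigr)$$
with constants depending only on $g$, whence the second.
\end{proof}

\begin{coro}\label{criterion} For any prime $p$ and any integer $g\geq0$, the following conditions are equivalent:
\begin{enumerate}
\item Every curve of genus $g$ over $\overline\FF_p$ is solvable.
\item $g\leq6$.
\end{enumerate}
\end{coro}

\begin{proof} A curve of genus at most $6$ has a non-constant function of degree at most $4$ (cf.~\cite{KL}). After extracting $p$-th roots, we may assume that it is separable, and its monodromy group then lies in the solvable group $S_4$. The converse follows from Theorem~\ref{finite}.
\end{proof}

\begin{rema} These results concern maps from the curve itself to the line. They say nothing on Zariski's further conjecture that a general curve of genus at least $7$ is not even dominated by a solvable curve.
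\end{rema}

\section{Some examples}

\subsection{Covers of unbounded degree}

The exceptions of Theorem~\ref{main} do occur. Suppose that $m=2g+1$ is prime to $p(p-1)$, which is automatic for $p=2$. Let $q=p^a$, where $a>m$ is a prime number, so that $m$ is prime to $q-1$. The curve $t^m=x(x-1)^{q-1}$ is totally ramified over $x=0,1,\infty$ and has genus $g$. In terms of $w=1/(x-1)$, its equation becomes
$$t^mw^q-w-1=0$$
The differences of the roots of this irreducible polynomial are $0$ and the solutions of $\delta^{q-1}=t^{-m}$. The monodromy group of $t$ is therefore $\FF_q\rtimes\FF_q^*$, which is primitive and solvable. So the bound on the degree which holds over the complex numbers is false in characteristic $p$.

\subsection{Genus two}

For $g=2$, the relation $m-\gcd(m,q-1)=4$ has three solutions. A curve of genus two with an indecomposable solvable map to the line of degree $q>N(2)$ must thus appear in the following table.

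\vskip.3cm
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$m$ & Condition on $q$ & Curve\\
\hline
$5$ & $q\equiv2,3,4\pmod5$ & $v^2-v=u^5$\\
\hline
$6$ & $q\equiv5\pmod6$ & $v^2=u^6+1$\\
\hline
$8$ & $q\equiv5\pmod8$ & $v^2=u^5-u$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{Conrad} B. Conrad, Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem, {\it Enseign. Math.} 52 (2006), 37--108.
\bibitem{DM} P. Deligne and D. Mumford, The irreducibility of the space of curves of given genus, {\it Publ. Math. IH\'ES} 36 (1969), 75--109.
\bibitem{FvdG} C. Faber and G. van der Geer, Complete subvarieties of moduli spaces and the Prym map, {\it J. Reine Angew. Math.} 573 (2004), 117--137.
\bibitem{GP} D. Glass and R. Pries, Hyperelliptic curves with prescribed $p$-torsion, {\it Manuscripta Math.} 117 (2005), 299--317.
\bibitem{Guralnick} R. Guralnick, Monodromy groups of coverings of curves, in {\it Galois groups and fundamental groups}, MSRI Publ. 41, Cambridge Univ. Press, 2003, 1--46.
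\bibitem{GT} R. Guralnick and J. Thompson, Finite groups of genus zero, {\it J. Algebra} 131 (1990), 303--341.
\bibitem{Huppert} B. Huppert, {\it Endliche Gruppen I}, Springer, 1967.
\bibitem{Katz} N. Katz, Travaux de Laumon, S\'em. Bourbaki, exp. 691, {\it Ast\'erisque} 161--162 (1988), 105--132.
\bibitem{KL} S. Kleiman and D. Laksov, On the existence of special divisors, {\it Amer. J. Math.} 94 (1972), 431--436.
\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, {\it Amer. J. Math.} 76 (1954), 819--827.
\bibitem{MW} O. Manz and T. Wolf, {\it Representations of solvable groups}, Cambridge Univ. Press, 1993.
\bibitem{Neubauer} M. Neubauer, On monodromy groups of fixed genus, {\it J. Algebra} 153 (1992), 215--261.
\bibitem{Poonen} B. Poonen, Varieties without extra automorphisms I: curves, {\it Math. Res. Lett.} 7 (2000), 67--76.
\bibitem{Seress} \'A. Seress, The minimal base size of primitive solvable permutation groups, {\it J. London Math. Soc.} 53 (1996), 243--255.
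\bibitem{Serre} J.-P. Serre, {\it Local fields}, Springer, 1979.
\bibitem{Stichtenoth} H. Stichtenoth, \"Uber die Automorphismengruppe eines algebraischen Funktionenk\"orpers von Primzahlcharakteristik I, {\it Arch. Math.} 24 (1973), 527--544.
\bibitem{Subrao} D. Subrao, The $p$-rank of Artin--Schreier curves, {\it Manuscripta Math.} 16 (1975), 169--193.
\bibitem{Viehmann} E. Viehmann, The global structure of moduli spaces of polarized $p$-divisible groups, {\it Doc. Math.} 13 (2008), 825--852.
\bibitem{Zariski} O. Zariski, Sull'impossibilit\`a di risolvere parametricamente per radicali un'equazione algebrica $f(x,y)=0$ di genere $p>6$ a moduli generali, {\it Atti Accad. Naz. Lincei Rend.} (6) 3 (1926), 660--666.
\end{thebibliography}

\end{document}
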